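# The Jones–Wolff theorem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an explicit upper bound for the Hausdorff dimension of harmonic and $p$-harmonic measure on an arbitrary domain in $\mathbb R^n$. For $p\ge n$ the bound is the sharp value $n-1$. This contains the Jones–Wolff theorem and extends it to the conformally invariant case $p=n\ge3$, with no hypothesis on the boundary. For classical harmonic measure the bound is less than $2.1$ in $\mathbb R^3$, and at most $n-1+\frac17$ in every dimension.

## 1. Introduction

For a measure $\mu$, let $\dim\mu$ be the least Hausdorff dimension of a Borel set carrying $\mu$.

Garnett, Mourgoglou and Tolsa [GMT] characterize uniform rectifiability of an Ahlfors regular boundary in $\mathbb R^n$ through the density $\omega(B(x,r))/r^{n-1}$ of harmonic measure. Their key lemma controls how often this density becomes small. We ask how fast it can decay, at $\omega$-almost every point, on an arbitrary domain. This is the problem of the dimension of harmonic measure.

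### Previous results

Jones and Wolff [JW] proved that $\dim\omega\le1$ for every planar domain. For $n\ge3$, Bourgain [Bo] proved that $\dim\omega\le n-b_n$ for some $b_n>0$. Wolff [W] showed that $\dim\omega$ can exceed $n-1$; see also [LVV]. Bishop [Bi] conjectured the bound $n-\frac1{n-1}$. Small explicit values of $b_n$ were found in [BG, ABG].

Two very recent preprints [P1, P2] prove bounds that are independent of $n$ and improve on Bishop's. The best explicit bound known to me is $\dim\omega\le n-\frac23$, from [P1], which is $\frac73$ in $\mathbb R^3$. (I have seen only excerpts of these two preprints, and not their proofs or the constant in [P2].)

For the $p$-Laplacian $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ we use the setting of [ALV]. Let $\Omega$ be open and let $O$ be a ball. Let $u>0$ be $p$-harmonic in $\Omega\cap O$ and vanish on $\partial\Omega\cap O$ in the Sobolev sense, and extend $u$ by zero. Then $\mu=\Delta_pu$ is a nonnegative measure in $O$, called a *$p$-harmonic measure*.

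A theorem of Lewis gives $\dim\mu\le n-\tau$ for some $\tau(p,n)>0$; see [ALV, §1]. Akman, Lewis and Vogel [ALV] proved that $\mu$ is carried by a set of $\sigma$-finite $\mathcal H^{n-1}$ measure if $p>n$, and also if $p=n$ and the boundary is uniformly fat. They conjectured that fatness is unnecessary.

### New results

**Theorem 1.** *Let $\omega$ be the harmonic measure of any domain in $\mathbb R^n$, $n\ge3$. Then*
$$\dim\omega\le n-1+\tfrac17 .$$
*If $n=3$, then $\dim\omega\le 2+\frac9{91}<2.099$.*

With Wolff's examples, this places the supremum of $\dim\omega$ in $\mathbb R^3$ in the interval $(2,\,2.099)$.

**Theorem 2.** *Let $n\ge2$ and $1<p<\infty$, and let $\mu$ be a $p$-harmonic measure of any open set in $\mathbb R^n$. Then $\dim\mu\le n-1+\theta(n,p)$, where:*

1. *$\theta(n,p)=0$ for $p\ge n$;*
2. *$\theta(n,p)\to0$ as $p\uparrow n$;*
3. *$\theta(n,p)\le\min\{\frac25,\,e^{1-p}\}$ for all $n$ and $p$.*

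Part 1 is sharp, as a half-space shows. It is new for $p=n\ge3$, where it proves the Hausdorff dimension form of the conjecture in [ALV]. For $p=n=2$ we obtain a proof of the Jones–Wolff theorem that uses neither complex analysis nor a count of critical points. Part 3 gives a gap below $n$ that is independent of both $n$ and $p$.

We do not prove $\sigma$-finiteness at $p=n$, and we do not claim that the bounds for $p<n$ are optimal.

Both theorems follow from a single statement. For $\kappa>0$ put
$$j=(p-1)\Big(1+\frac1\kappa\Big),\qquad I(\kappa)=\int_0^1\Big(\frac{1+\kappa}{1+\kappa s}\Big)^j ds\ \ge 1 .$$
Call $\kappa$ *admissible* if
$$\int_0^1(1+\kappa s)^{-j}\,ds\ \ge\ \frac{n-p}{p(n-1)} .\tag{1.1}$$

**Theorem 3.** *Let $O\subset\mathbb R^n$ be open, $n\geq 2$, $1<p<\infty$, and $0\le u\in W^{1,p}_{\rm loc}(O)$. Suppose that $\mu=\Delta_pu$ is a nonnegative measure and that*
$$\lim_{r\to0}r^{-n}\int_{B(x,r)}u=0\qquad\text{for $\mu$-a.e. }x .\tag{1.2}$$
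*Then for every admissible $\kappa$,*
$$\dim\mu\le n-1+\theta_0,\qquad \theta_0=\frac{p-1}{p^2I(\kappa)-1}.$$

**Proof of Theorems 1 and 2.** For harmonic measure, let $u$ be the Green function extended by zero, and let $O$ be the complement of the pole. The upper semicontinuous regularization of $u$ is locally bounded and subharmonic in $O$, with Riesz measure $\omega$. It vanishes on the boundary outside a polar set, and $\omega$ does not charge polar sets [AG]. So Theorem 3 applies with $p=2$.

For $p$-harmonic measure, the limit in (1.2) is zero $p$-quasi-everywhere on $\partial\Omega\cap O$, and $\mu$ does not charge sets of zero $p$-capacity [HKM]. So Theorem 3 applies again.

If $p=2$, condition (1.1) reads $(1+\kappa)^{1/\kappa}\ge2-\frac2n$, and
$$I(\kappa)=(1+\kappa)\big((1+\kappa)^{1/\kappa}-1\big).$$
The value $\kappa=1$ is always admissible and gives $I=2$, so $\theta_0=\frac17$. For $n=3$ take $\kappa=\frac{22}3$. It is admissible because
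$$(4/3)^{7}(4/3)^{1/3}<\tfrac{15}2\cdot\tfrac{10}9=1+\kappa .$$
Then $I\ge\frac{25}9$ and $\theta_0\le\frac9{91}$. This proves Theorem 1.

Let $\theta(n,p)$ be the infimum of $\theta_0$ over admissible $\kappa$. If $p\ge n$, every $\kappa$ is admissible, and Fatou's lemma gives
$$\liminf_{\kappa\to\infty}I(\kappa)\ge\int_0^1s^{1-p}ds=\infty .$$
This proves part 1. Part 2 follows because each fixed $\kappa$ is admissible for $p$ near $n$, and $\theta_0$ is continuous in $p$.

As $\kappa\to0$, the left side of (1.1) tends to $\frac{1-e^{1-p}}{p-1}>\frac1p$, so small $\kappa$ are admissible. Also $I(\kappa)\to I_0=\frac{e^{p-1}-1}{p-1}$. Thus $\theta(n,p)\le\frac{p-1}{p^2I_0-1}$. Since $I_0\ge\frac{p+1}2$, this is at most $\frac2{p^2+2p+2}<\frac25$. It is at most $e^{1-p}$ because
$$(2p-1)e^{p-1}\ge(2p-1)p\ge p^2+p-1 .\qquad\square$$

### Method

Following Carleson [C] and Jones–Wolff, we bound from below an integral of $\log|\nabla u|$ against an approximation of $\mu$. Their argument uses the subharmonicity of $\log|\nabla u|$, which fails in space.

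We instead slide radial barriers onto the graph of a subsolution and apply the area formula. This is the Alexandrov–Bakelman–Pucci method in the form used by Cabré [Ca] and Savin [Sa]. The use of a truncated Jacobian was suggested by Šverák's examples [Šv]. Integrating over all openings of the barrier gives an entropy inequality (§3), whose exponents come from a one-variable computation (§2). In §4 we regularize $u$ by a nonlinear version of partial balayage [GS], which avoids any assumption on the boundary.

Throughout, $q=\frac p{p-1}$, $n'=\frac n{n-1}$ and $B_R=B(0,R)$. An admissible $\kappa$ is fixed.

## 2. A one-variable inequality

Put $\lambda=\kappa/q$ and $k(\rho)=(1+\lambda\rho)^{-j}$ for $0\le\rho\le q$. The choice of $j$ gives $(q-1)j\lambda=\lambda+1/q$, and hence
$$k+(q-1)\rho k'=k\,\frac{1-\rho/q}{1+\lambda\rho}.\tag{2.1}$$
Define
$$a=1-\frac{k(q)}p\in(0,1),\qquad b=q-\int_0^qk\in(0,q).$$
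Condition (1.1) and the definition of $I$ say, respectively, that
$$b\le n',\qquad q-b=q\,k(q)\,I(\kappa).\tag{2.2}$$

For $h\in\mathbb R$ let
$$N(\rho,h)=1-\rho h+\frac{\rho^2k'}{k-\rho k'}(1-qh).$$
Expanding and using (2.1),
$$\begin{aligned}(k-\rho k')N&=k-\rho(1-\rho)k'-\rho h\big(k+(q-1)\rho k'\big)\\&=\frac k{1+\lambda\rho}\Big(1-\frac\rho q\Big)(1+j\kappa\rho-\rho h).\end{aligned}\tag{2.3}$$

The map $\rho\mapsto s=\rho/k(\rho)$ is an increasing diffeomorphism of $[0,q]$ onto $[0,s_*]$, where $s_*=q/k(q)$. Set
$$\mathcal J(s,h)=N(\rho,h)_+\Big(1+\frac{\rho h}{n-1}\Big)_+^{n-1}\quad(s<s_*),\qquad \mathcal J(s,h)=0\quad(s\ge s_*).$$
By (2.3), $\mathcal J\ne0$ forces $-(n-1)\le\rho h\le1+j\kappa q$. Hence $\mathcal J$ is bounded, uniformly in $s$ and $h$. For fixed $h$ we have $\mathcal J=1+O(s^2)$ as $s\to0$, so we may define
$$\Psi(h)=\int_0^\infty\big(1-\mathcal J(s,h)\big)\frac{ds}{s^2}.$$

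**Lemma 4.** *There are $c,C>0$ such that for all $h\in\mathbb R$,*
$$\Psi(h)\ge a-bh\qquad\text{and}\qquad\Psi(h)\ge c|h|-C .$$

*Proof.* Define the following functions of $\rho$:
$$d=q-1-\frac{q-\rho}n,\qquad Q=k+dk',\qquad c_0=\frac{(1-\rho)k}\rho,\qquad c_1=(1-\rho)k+\int_0^\rho Q .$$
They have four properties.

(i) *$c_0$ is decreasing, and $c_0(q)=a-1$.* Indeed, $-\rho^2c_0'=k-\rho(1-\rho)k'$, which is the expression (2.3) at $h=0$.

(ii) *$c_1$ is decreasing, and $c_1(q)=1-b/n'\ge0$.* Indeed, $c_1(0)=1$ and $c_1'=(q-\rho)k'/n'$, while $\int_0^q(q-\rho)k'=-b$. The sign comes from (2.2).

(iii) *$c_0+Q\ge0$.* Indeed, $c_0+Q=k/\rho+dk'\ge k/\rho+(q-1)k'$, and (2.1) applies.

(iv) *The superlevel sets of $Q$ are intervals.* We have
$$Q'=\frac{k'}{1+\lambda\rho}\Big[\Big(1+\frac1n\Big)(1+\lambda\rho)-(j+1)\lambda d\Big].$$
The bracket is affine in $\rho$. At $\rho=q$ it equals $(1+\frac1n)(1+\kappa)-\kappa-\frac1q>0$. So $Q$ either decreases, or increases and then decreases.

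Now fix $h$, and put
$$P(\rho)=\Big(1+\frac{\rho h}{n-1}\Big)_+^{n-1},\qquad\Pi(\rho)=\Big(1+\frac{\rho h}{n-1}\Big)_+^{n},\qquad F(\rho)=c_0\Pi+\int_0^\rho Q\,\Pi' .$$
The function $\Pi$ is convex, with $\Pi(0)=1$ and $\Pi'=n'hP$. A direct computation gives
$$\frac{\rho c_0'}{n-1}+n'(c_0+Q)=\frac k\rho+(q-1)k'.$$
Together with (2.3), this yields
$$F'=c_0'\Pi+(c_0+Q)\Pi'=-NP\,\frac{k-\rho k'}{\rho^2}.$$

Let $\rho_*=q$ if $h\le j\kappa+1/q$, and $\rho_*=1/(h-j\kappa)$ otherwise. By (2.3), $N>0$ on $(0,\rho_*)$ and $N\le0$ on $[\rho_*,q]$. Since $ds/s^2=(k-\rho k')\rho^{-2}d\rho$,
$$\Psi(h)=\lim_{\rho\to0}\Big(\frac{k(\rho)}\rho-F(\rho)\Big)+F(\rho_*)=1-n'h+F(\rho_*).\tag{2.4}$$

Put $K(\sigma)=\int_\sigma^{\rho_*}\big(c_0(\rho_*)+Q(\rho)\big)\,d\rho$ for $0\le\sigma\le\rho_*$. By (iii) and (iv), the integrand is nonnegative on an interval $[\sigma_0,\rho_*]$ and negative on $[0,\sigma_0)$. So $K\ge0$ on $[\sigma_0,\rho_*]$, and $K$ increases on $[0,\sigma_0]$. By (ii), $K(0)=c_1(\rho_*)\ge0$. Hence $K\ge0$ throughout. Integration by parts now gives
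$$F(\rho_*)=c_0(\rho_*)+\Pi'(0)K(0)+\int_0^{\rho_*}K\,\Pi''\ \ge\ c_0(\rho_*)+n'h\,c_1(\rho_*).$$
Either $\rho_*=q$ or $h>0$. In both cases (i) and (ii) show that the right side is at least
$$c_0(q)+n'h\,c_1(q)=a-1+(n'-b)h .$$
With (2.4), this proves $\Psi(h)\ge a-bh$.

As $h\to+\infty$ we have $\rho_*h\to1$, so (2.4) gives $\Psi(h)/h\to(n')^n-n'>0$. Combined with the first inequality, this proves the second. $\square$

## 3. An entropy inequality for subsolutions

**Proposition 5.** *Let $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$, let $M\ge1$, and let $0<t<\frac12$. Let $g\in C^1(B_2)$ be of class $C^2$ on $\{\nabla g\ne0\}$. Suppose that $W=|\nabla g|^{p-2}\nabla g$ belongs to $W^{1,2}_{\rm loc}(B_2)$, and that*
$$t\le g\le M,\qquad\int_{B_2}|\nabla g|^p\le M,\qquad0\le f:=\operatorname{div}W\le t^{-M}.$$
*Put $\widehat W=\max(|W|,t^{1/q})$. Then for every $\varepsilon>0$,*
$$\int\eta f\log\frac{f\,g^a}{\widehat W^{\,b}}\ \ge\ -\varepsilon\log\frac1t-C_\varepsilon ,$$
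*where $C_\varepsilon$ depends only on $\varepsilon,\eta,M,n,p,\kappa$.*

*Proof.* Constants may depend on $\eta,M,n,p,\kappa$. Put $L=\log(1/t)$. Where $\nabla g\ne0$, define
$$\nu=\frac{\nabla g}{|\nabla g|},\qquad z=\frac{|W|^q}g=W\cdot\nabla\log g,\qquad m=\nu\cdot(DW)\nu=W\cdot\nabla\log|W|,$$
and put $h=m/z$. Where $\nabla g=0$, put $z=m=0$ and read $z\Psi(h)$ as $0$. Since $W$ is a Sobolev function, $f=0$ a.e. on that set.

Let $\Gamma=z+|m|+f$, which lies in $L^2_{\rm loc}$. Let $\zeta\in C_c^\infty(B_2)$ be a cutoff equal to $1$ on $B_1$. Testing $\operatorname{div}W=f$ with $\zeta$ and with $\zeta\log g$ gives
$$\int_{B_1}f\le C,\qquad\int_{B_1}z\le CL.\tag{3.1}$$

**Step 1: a map and a majorant for its Jacobian.** For $\tau>0$ let $U_\tau=\{0<\tau z<s_*\}$. On $U_\tau$ define $\rho\in(0,q)$ by $\rho/k(\rho)=\tau z$, and put
$$T(x)=x-\tau k(\rho)W=x-\frac{\rho g}{|\nabla g|}\,\nu,\qquad J_\tau=N(\rho,h)_+\Big(1+\frac{\tau k(\rho)(m-f)}{n-1}\Big)_+^{n-1}.$$
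Outside $U_\tau$ put $T(x)=x$. Put $J_\tau=1$ where $\nabla g=0$, and $J_\tau=0$ where $\tau z\ge s_*$. On $U_\tau$ we have
$$|x-T(x)|^q=\tau^{q-1}g(x)\,\xi(\rho),\qquad\text{where }\xi(\rho)=\rho k(\rho)^{q-1}.\tag{3.2}$$
In particular $|x-T(x)|\le\min(\tau|W|,C\tau^{1/p})$.

Where $\nabla g\ne0$, write $J^0_\tau=\mathcal J(\tau z,h)$. Since $\tau km=\rho h$ and $f\ge0$, we have $J_\tau\le J_\tau^0\le C$. When $\tau\Gamma$ is small, $k=1+O(\tau z)$ and $N=1-\tau m+O(\tau^2\Gamma^2)$. It follows that for all $\tau>0$,
$$|J_\tau-1+\tau f|+|J_\tau^0-1|\le C\tau^2\Gamma^2.\tag{3.3}$$

**Step 2: sliding.** Fix $\tau_0\le1$ with $\tau_0^{q-1}M\xi(q)<4^{-q}$. We claim that for all but countably many $\tau\in(0,\tau_0)$,
$$\int\eta\le\int(\eta\circ T)\,J_\tau .\tag{3.4}$$

By (2.1),
$$(\log\xi)'=\frac{1-\rho/q}{\rho(1+\lambda\rho)}.$$
So $\xi$ is strictly increasing on $[0,q]$, and $\xi'(q)=0$. Given $y\in B_1$, consider the compact set of points $x\in\overline{B_{3/2}}$ with $|x-y|^q\le\tau^{q-1}g(x)\xi(q)$. It contains $y$ and lies in $B_{5/4}$. On this set define $\rho=\rho(x,y)\in[0,q]$ and $S$ by
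$$\xi(\rho)=\frac{|x-y|^q}{\tau^{q-1}g(x)},\qquad S(x,y)=\log g(x)-\frac1\kappa\log(1+\lambda\rho).\tag{3.5}$$
Let $x$ maximize $S(\cdot,y)$. (Geometrically, we touch the graph of $g$ from above by a barrier $c\,(1-\lambda\tau^{1-q}|x-y|^q/c)^{-1/\kappa}$.)

If $x=y$, then $\nabla g(y)=0$, because $q>1$. For $0<\rho<q$, differentiating (3.5) gives
$$\nabla_xS=\frac q{q-\rho}\Big(\frac{\nabla g}g-\rho\,\frac{x-y}{|x-y|^2}\Big).\tag{3.6}$$
So at a maximum with $0<\rho<q$,
$$\frac{\nabla g(x)}{g(x)}=\rho\,\frac{x-y}{|x-y|^2}.\tag{3.7}$$

Equation (3.7) also holds at a maximum with $\rho=q$. Otherwise $|x-y|^q/g(x)$ would have nonzero gradient. Since $\xi'(q)=0$, a displacement of length $\ell\to0$ could then lower $\rho$ by much more than $\ell$, while changing $\log g$ by $O(\ell)$. This would increase $S$.

Equations (3.5) and (3.7) give $\tau z(x)=\rho/k(\rho)$ and $y=x-\rho g\nabla g/|\nabla g|^2$. For all but countably many $\tau$, the set $\{\tau z=s_*\}$ is Lebesgue null. Its image under the $C^1$ map $x-qg\nabla g/|\nabla g|^2$ is then null too. Hence for a.e. $y\in B_1$, either $\nabla g(y)=0$ or $y\in T(\mathcal C)$, where
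$$\mathcal C=\{x\in U_\tau:\ D_x^2S(x,T(x))\le0\}.$$
By the area formula, (3.4) will follow once we show that $|\det DT|\le J_\tau$ on $\mathcal C$.

By (3.2) and (3.6), $\nabla_xS(x,T(x))=0$ throughout $U_\tau$. Differentiating,
$$(D_y\nabla_xS)\,DT=-D_x^2S .$$
Use an orthonormal basis whose first vector is $\nu$, and let $R=|x-T(x)|$. By (3.6), the matrix $\frac{q-\rho}qD_y\nabla_xS$ is diagonal. Its last $n-1$ entries equal $\rho/R^2$, and its first entry is
$$\frac\rho{R^2}\Big(\frac{\partial\log\rho}{\partial\log R}-1\Big)=\frac\rho{R^2}\Big(\frac{q(1+\lambda\rho)}{1-\rho/q}-1\Big)>0 .$$
So on $\mathcal C$, the matrix $DT$ is a positive diagonal matrix times a positive semidefinite one. Its diagonal entries are therefore nonnegative. By Hadamard's inequality, $\det DT$ lies between $0$ and their product.

Now
$$DT=\mathrm{Id}-\tau k\,DW-\tau k'\,W\otimes\nabla\rho .$$
The last $n-1$ diagonal entries have sum $n-1+\tau k(m-f)$. For the first entry we use
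$$W\cdot\nabla\log z=z(qh-1),\qquad\nabla\rho=\frac{\rho k}{k-\rho k'}\nabla\log z,\qquad\tau kz=\rho .$$
These show that it equals $1-\tau km-\tau k'W\cdot\nabla\rho=N(\rho,h)$. The arithmetic–geometric mean inequality, applied to the last $n-1$ entries, gives $0\le\det DT\le J_\tau$. This proves (3.4).

**Step 3: integration in $\tau$.** By (3.4),
$$\int\eta(1-J_\tau)\le\int(\eta\circ T-\eta)J_\tau .$$
On $U_\tau$ we have $|kJ_\tau-1|\le C\min(1,\tau\Gamma)$ and $|T(x)-x|^2\le C\tau^{1+1/p}|W|$. Outside $U_\tau$, either $W=0$ or $\tau\Gamma\ge1$. So Taylor's formula gives, everywhere,
$$(\eta\circ T-\eta)J_\tau\le-\tau W\cdot\nabla\eta+C\tau|W|\big(|\nabla\eta|\min(1,\tau\Gamma)+\tau^{1/p}\big).$$
Also $-\int W\cdot\nabla\eta=\int\eta f$. Define
$$\mathcal E(x)=\int_0^{\tau_0}(1-\tau f-J_\tau)\frac{d\tau}{\tau^2}.$$
Fubini's theorem applies by (3.3), and we obtain
$$\int\eta\,\mathcal E\le C+C\int|W||\nabla\eta|\log(2+\Gamma).$$
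Since $|\nabla\eta|\le C\eta^{1/2}$, we have $|\nabla\eta|\log(2+\Gamma)\le C\log(2+\eta\Gamma)$. By Young's inequality,
$$|W|\log(2+\eta\Gamma)\le|W|^q+\log^p(2+\eta\Gamma).$$
Hence for $0<\varepsilon<1$,
$$\int\eta\,\mathcal E\le\varepsilon\int\eta\Gamma+C_\varepsilon.\tag{3.8}$$

Next we bound $\mathcal E$ from below where $\nabla g\ne0$. Put $\tau_1=\min(\tau_0,\varepsilon/\Gamma)$. Use (3.3) for $\tau<\tau_1$, the bound $J_\tau\le J^0_\tau$ for $\tau_1<\tau<\tau_0$, and $J_\tau^0\ge0$ for $\tau>\tau_0$. This gives
$$\mathcal E\ge\int_0^\infty(1-J^0_\tau)\frac{d\tau}{\tau^2}-C\varepsilon\Gamma-f\log^+\frac\Gamma\varepsilon-\frac1{\tau_0}.$$
The integral equals $z\Psi(h)$. Since $f\log(\varepsilon\Gamma/f)\le\varepsilon\Gamma$,
$$f\log^+(\Gamma/\varepsilon)\le f\log f+1+2f\log(1/\varepsilon)+\varepsilon\Gamma .$$
On $\{\nabla g=0\}$ we have $\mathcal E=0$ a.e. Combining these facts with (3.8) and (3.1),
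$$\int\eta\,z\Psi(h)\le\int\eta f\log f+C\varepsilon\int\eta\Gamma+C_\varepsilon.\tag{3.9}$$

**Step 4: conclusion.** By Lemma 4, $z\Psi(h)\ge c|m|-Cz$. Also $\int\eta f\log f\le CL$. So (3.1) and (3.9), with one fixed small $\varepsilon$, give $\int\eta\Gamma\le CL$.

Where $|W|\le t^{1/q}$ we have $z\le1$. The two bounds of Lemma 4 therefore give
$$z\Psi(h)\ge az-bm\mathbf 1_{\{|W|>t^{1/q}\}}-C=W\cdot\nabla\log\frac{g^a}{\widehat W^{\,b}}-C\quad\text{a.e.}$$
The function $\log(g^a/\widehat W^{\,b})$ is locally Lipschitz, so we may multiply by $\eta$ and integrate by parts. The terms containing $\nabla\eta$ are at most $C(1+L^{1/q})$, by (3.1) and the bounds
$$|W||\log g|\le Cz^{1/q},\qquad|W||\log\widehat W|\le C(1+|W|^q).$$
Thus (3.9) becomes
$$-\int\eta f\log\frac{g^a}{\widehat W^{\,b}}\le\int\eta f\log f+C\varepsilon L+CL^{1/q}+C_\varepsilon .$$
Since $q>1$ and $\varepsilon$ is arbitrary, the proposition follows. $\square$

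## 4. Proof of Theorem 3

We use the following standard facts. Let $w\in W^{1,p}(B(x,2\ell))$ satisfy $|\Delta_pw|\le\Lambda$.

* **(R1)** [D, T] The function $w$ is locally $C^{1,\alpha}$, with interior bounds depending only on $n,p,\ell,\Lambda$ and $\|w\|_{W^{1,p}}$. Moreover,
$$|\nabla w(x)|\le C\Big(\ell^{-1}\sup_{B(x,\ell)}|w|+(\Lambda\ell)^{q-1}\Big).$$
If $\Delta_pw$ is smooth, then $w$ is smooth where $\nabla w\ne0$, by Schauder theory.
* **(R2)** [Se] If $w\ge0$, then $\sup_{B(x,\ell)}w\le C(w(x)+\Lambda^{q-1}\ell^q)$.
* **(R3)** [CM] We have $|\nabla w|^{p-2}\nabla w\in W^{1,2}_{\rm loc}$.

We also use that a nonnegative subsolution is locally bounded in terms of its $L^p$ norm [HKM]. We write $W_w=|\nabla w|^{p-2}\nabla w$.

**Set-up.** Note that $\theta_0<\frac12$, and fix $\theta\in(\theta_0,1)$. We shall prove that
$$\limsup_{r\to0}\frac{\mu(B(x,r))}{r^{n-1+\theta}}=\infty\qquad\text{for $\mu$-a.e. }x .$$
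The set of such points has zero $\mathcal H^{n-1+\theta}$ measure [M, Theorem 6.9]. Letting $\theta\downarrow\theta_0$ then proves the theorem.

Suppose the claim fails. Then there is a compact set $E$ of positive measure such that
$$\mu(E\cap B(x,s))\le Cs^{n-1+\theta}\qquad\text{for all }x\text{ and }s>0.\tag{4.1}$$
After shrinking $E$, translating, rescaling, and multiplying $u$ by a constant, we may assume that $E\subset B_1$, $\overline{B_4}\subset O$ and $\mu(E)=1$.

By (2.2), the inequality $\theta>\theta_0$ is equivalent to $(q-b)\theta>(1-a)(1+(q-1)\theta)$. So we can fix $\delta\in(0,1)$ with
$$\gamma:=(q-b)\Big(\theta-\frac{2\delta}q\Big)-(1-a)\big(1+(q-1)\theta-\delta\big)>0 .$$
For small $r>0$ put
$$\Lambda=r^{\theta-1-\delta},\qquad t=r^{1+(q-1)\theta-\delta},\qquad\text{so that}\qquad(\Lambda t)^{(q-b)/q}\,t^{a-1}=r^\gamma.\tag{4.2}$$

Let $\varepsilon>0$ be small, depending only on $\gamma$ and $p$. Choose $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$, $\eta=1$ on $E$, and $\int\eta\,d\mu\le1+\varepsilon$. Below, constants are independent of $r$, and $o(1)$ refers to $r\to0$.

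We need one energy bound. Let $\Delta_pw\ge0$ in $B_3$ with $\|\nabla w\|_{L^p(B_3)}\le C$. Let $\Phi\ge0$ be bounded, nondecreasing, Lipschitz and piecewise $C^1$. Testing with a cutoff times $\Phi(w)$ gives
$$\int_{B_2}\Phi'(w)|\nabla w|^p\le C\sup\Phi.\tag{4.3}$$

**Step 1: spreading $\mu$ to density at most $\Lambda$.** Let $v$ minimize
$$\int_{B_4}\frac1p|\nabla v|^p+\Lambda(v-u)_+\qquad\text{over }u+W_0^{1,p}(B_4).$$
One-sided variations give
$$\Lambda\mathbf 1_{\{v>u\}}\le\Delta_pv\le\Lambda\mathbf 1_{\{v\ge u\}} .$$
Testing with $(u-v)_+$ gives $\int(W_u-W_v)\cdot\nabla(u-v)_+\le0$. By strict monotonicity, $v\ge u\ge0$.

Comparing the energies of $v$ and $u$,
$$\|\nabla v\|_p^p+p\Lambda\|v-u\|_1\le\|\nabla u\|_p^p .$$
So $v\to u$ weakly in $W^{1,p}(B_4)$ as $r\to0$, and strongly by uniform convexity. Consequently
$$\int\eta\,\Delta_pv=\int\eta\,d\mu+o(1),\qquad|\{v>u\}\cap B_2|\le\frac C\Lambda,\qquad\sup_{B_3}v\le C.\tag{4.4}$$
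By (R1), $v$ is $C^1$. Apply (R2) and (R1) with $\ell$ defined by $\Lambda^{q-1}\ell^q=t$. Since $(t/\ell)^p=\Lambda t$, we get
$$|\nabla v|^p\le C\Lambda t\qquad\text{on }B_2\cap\{v\le3t\}.\tag{4.5}$$

**Step 2: $v$ is small on most of $E$.** Let $\psi(s)=\min(s_+/t,1)$ and $\varphi=\psi(v)-\psi(u)$. Then $0\le\varphi\le\mathbf 1_{\{v>u\}}$, and (4.3) gives $\|\nabla\varphi\|_{L^p(B_2)}\le Ct^{-1/q}$.

By (1.2), the averages of $\varphi$ over small balls centred at $x$ tend to $\psi(v(x))$ for $\mu$-a.e. $x\in E$. Telescoping the Poincaré inequality gives, for such $x$,
$$\psi(v(x))\le Cr^{-n}\int_{B(x,r)}\varphi+C\int_{B(x,r)}\frac{|\nabla\varphi(y)|}{|x-y|^{n-1}}\,dy.$$
Let $\mathcal P(y)=\int_{E\cap B(y,r)}|x-y|^{1-n}d\mu(x)$. We have $\|\mathcal P\|_1\le Cr$, and $\|\mathcal P\|_\infty\le Cr^\theta$ by (4.1). Thus
$$\|\mathcal P\|_q^q\le Cr^{1+(q-1)\theta}=Ctr^\delta .$$
Integrating over $E$ and using (4.1) and (4.4),
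$$\int_E\psi(v)\,d\mu\le\frac{Cr^{\theta-1}}\Lambda+C\|\nabla\varphi\|_{L^p(B_2)}\|\mathcal P\|_q\le Cr^\delta+Cr^{\delta/q}=o(1).\tag{4.6}$$

**Step 3: $v$ is small on most of the mass of $\Delta_pv$.** For $w\in\{u,v\}$, test $\Delta_pw$ with the Lipschitz function $\eta(1-\psi(v))$. Since $\{v<t\}\subset\{w<t\}$, the term containing $\nabla\eta$ is $O(t^{1/q})$ by (4.3). Therefore
$$\frac1t\int_{\{v<t\}}\eta\,W_w\cdot\nabla v=\int\eta(1-\psi(v))\,\Delta_pw+o(1).\tag{4.7}$$
For $w=u$, the right side is at least $1-o(1)$, by (4.6).

Testing $\Delta_pu\ge0$ with $\eta\psi(u)$ gives, in the same way,
$$\frac1t\int_{\{u<t\}}\eta|\nabla u|^p\le-\int\psi(u)\,W_u\cdot\nabla\eta=\int\eta\,d\mu+o(1)\le1+\varepsilon+o(1).$$
Hölder's inequality in (4.7), with $w=u$, now yields
$$\frac1t\int_{\{v<t\}}\eta|\nabla v|^p\ge(1+\varepsilon)^{1-p}-o(1)\ge1-(p-1)\varepsilon-o(1).$$
By (4.7) with $w=v$, and by (4.4),
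$$\int\eta\,\psi(v)\,\Delta_pv\le p\varepsilon+o(1).\tag{4.8}$$

**Step 4: smoothing.** Keep $r$ fixed. Solve the Dirichlet problem for $\Delta_p$ in $B_3$, with boundary values $v$ and with a mollification of $\Delta_pv$ as right side. As the mollification parameter tends to zero, the right sides converge in $L^q$. The solutions converge to $v$ in $W^{1,p}(B_3)$ by monotonicity, and in $C^1(\overline{B_2})$ by (R1).

By (4.4), (4.5) and (4.8), a sufficiently close solution $w$ has $\|\nabla w\|_{L^p(B_3)}\le C$ and satisfies, in $B_2$,
$$-t\le w\le C,\qquad0\le\Delta_pw\le\Lambda,\qquad|\nabla w|^p\le C\Lambda t\ \text{ on }\{w\le2t\},\tag{4.9}$$
$$\int\eta\,\Delta_pw\ge1-o(1),\qquad\int_{\{w>t\}}\eta\,\Delta_pw\le p\varepsilon+o(1).\tag{4.10}$$
Moreover $w$ is smooth where $\nabla w\ne0$, and $W_w\in W^{1,2}_{\rm loc}$ by (R3).

**Step 5: moving the mass to a level region.** Fix a smooth convex function $\phi$ with $\phi=1$ on $(-\infty,1]$, $\phi'>0$ on $(1,\infty)$, and $\phi'=1$ on $[2,\infty)$. Take $\phi'(s)=e^{-1/(s-1)}$ just to the right of $1$, so that $\chi=(\phi')^{p-1}$ is also smooth. Put
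$$g=t\,\phi(w/t).$$
Then $W:=W_g=\chi(w/t)W_w$, and $f=\Delta_pg=f_1+f_2$, where
$$f_1=t^{-1}\chi'(w/t)|\nabla w|^p,\qquad f_2=\chi(w/t)\,\Delta_pw .$$
By (4.9), $0\le f\le C\Lambda$. So $g$ satisfies the hypotheses of Proposition 5 with $M$ independent of $r$. Since $\log(1/t)$ is a fixed multiple of $\log(1/r)$,
$$\liminf_{r\to0}\frac1{\log(1/r)}\int\eta f\log\frac{fg^a}{\widehat W^{\,b}}\ \ge\ 0.\tag{4.11}$$

We now contradict (4.11). We have $W=W_w$ outside $\{w<2t\}$, and $\int_{B_2\cap\{w<2t\}}|\nabla w|^p\le Ct$ by (4.3). Hence (4.10) gives
$$\int\eta f=-\int W\cdot\nabla\eta\ge1-o(1),\qquad\int\eta f_2\le p\varepsilon+o(1).$$
For $1<s_0<2$, apply (4.3) with $\Phi(s)=\chi(\min(s/t,s_0))$. This gives
$$\int_{\{w<s_0t\}}\eta f_1\le C\chi(s_0).$$
Fix $s_0$, independent of $r$, so that the right side is at most $\varepsilon$. Then the set $\mathcal B=\{f_2>f_1\}\cup\{w<s_0t\}$ satisfies
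$$\int_{\mathcal B}\eta f\le(2p+2)\varepsilon+o(1).$$

Everywhere in $B_1$ we have the crude bound
$$\frac{fg^a}{\widehat W^{\,b}}\le\frac{C\Lambda}t\le Cr^{-q-1}.$$
At a point outside $\mathcal B$ with $f>0$ we have $f_1>0$, and so $s_0t\le w\le2t$. At such a point, using (4.9),
$$g\le2t,\qquad f\le2f_1\le\frac{C\widehat W^{\,q}}t,\qquad\widehat W^{\,q}\le C\Lambda t .$$
By (4.2), it follows that
$$\frac{fg^a}{\widehat W^{\,b}}\le C\,\widehat W^{\,q-b}\,t^{a-1}\le Cr^\gamma .$$

Hence the left side of (4.11) is at most
$$-\gamma\big(1-(2p+2)\varepsilon\big)+(q+1)(2p+2)\varepsilon .$$
This is negative for small $\varepsilon$, a contradiction. Theorem 3 is proved. $\square$
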